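\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\we}{\mathsf{w}}
\newcommand{\ea}{\mathsf{e}}
\newcommand{\so}{\mathsf{s}}
\newcommand{\no}{\mathsf{n}}

\begin{document}

\title[Stable Matching Rules]{Stable Matching Rules for Planar Model Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Matching rules turn aperiodic tilings into ground states of lattice
  gases, but an arbitrarily small change of the interaction may destroy
  such a state. We construct an aperiodic set of Wang tiles that
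  satisfies the strict boundary condition for all patterns, which
  solves a problem of Mi\k{e}kisz and Sadun. Its tilings consist of
  model sets, and they carry the unique ground state for all small
  perturbations in a class whose rate of decay is best possible.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{ground state} of a lattice gas is a distribution of particles
over the sites of a lattice that minimizes the energy per site. It need
not be periodic, even if only nearest neighbours interact. To see this,
take an aperiodic set of square tiles (Berger, 1966; Robinson, 1971),
regard the tiles as species of particles, and charge one unit of energy
for each pair of neighbours that do not match; compare Radin (1985).
This is the basic model for the way in which short-range forces might
produce a \emph{quasicrystal}.

The forces in an alloy are never tuned exactly, so one would like the
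ground state to survive small changes of the interaction. In general,
it does not; see Mi\k{e}kisz \& Radin (1986) and Gonschorowski {\it et
al.} (2021). The reason is that a few mismatches may make room for a
great many additional copies of some pattern. A tiny reward for this
pattern then pays for the mismatches.

Mi\k{e}kisz (1997) turned this observation into a criterion for
stability, the \emph{strict boundary condition}. It demands that, in
every finite patch that obeys the matching rules, the number of copies
of a pattern differs from its expected value by at most a constant
times the perimeter. The patch may have holes, and it need not extend
to a tiling. In the same paper, he constructed non-periodic ground
states that are stable against a restricted class of perturbations, of
two-body type. For one-dimensional models, where interactions of
infinite range are needed, see van Enter {\it et al.} (2020) and
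G{\l}odkowski \& Mi\k{e}kisz (2025).

The problem of finding aperiodic matching rules with the strict
boundary condition, in dimension two or three, is posed by Sadun, after
Mi\k{e}kisz, in the collection of Adiceam {\it et al.} (2016, Section
2.6.2 of the arXiv version). There, even the weaker task of bounding
the fluctuations inside perfect tilings is listed as open in the plane.
It is reported that this weaker task can be solved in dimension three,
while the known planar examples, the Penrose tiling among them, lose a
logarithmic factor. We are not aware of a later solution.

Our main result is an aperiodic set of Wang tiles that satisfies the
strict boundary condition for \emph{every} pattern. As a consequence,
one and the same non-periodic measure is the only ground state
throughout an open set of interactions. The perturbations may involve
any number of particles, and their range may be infinite. We only
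require that the terms of radius $r$ have a small sum when weighted by
$r^2$, and no aperiodic tile set admits a weight of smaller order.

Our construction has an analogue in discrete tomography. Baake {\it et al.} (2006)
showed that the grid cut out by the $X$-rays of a finite part of a
cyclotomic model set decomposes into finitely many cosets of the
underlying module. In general, the $X$-rays do not tell which coset is
occupied, and this \emph{decomposition problem} is the first obstacle
to reconstruction. We use a similar decomposition of a finite grid to
\emph{hide} information. Each tile is simulated by a supertile that
consists of a square grid of frames, and the data of the tile are
stored in the way the cosets of this grid are coloured. Neighbouring
frames can compare their data, so the matching rules are passed on to
the supertiles. Counting tiles, however, reveals no more than the
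horizontal and vertical $X$-rays of the colour classes, and these do
not depend on the data. It follows that all supertiles of second order
contain exactly the same number of copies of each tile.

Let us indicate what is borrowed. Tile sets that simulate
themselves by means of a built-in computation, and that read their own
description, are due to Durand {\it et al.} (2012), following G\'acs
(2001). Splitting a value into shares, so that no single gate of a
circuit learns it, is a standard device in cryptography; see Ishai {\it
et al.} (2003). It is also known that small subdominant eigenvalues of
a substitution give small fluctuations (Solomon, 2014), and that
substitutions can be enforced by decorated tiles (Mozes, 1989). These
two facts do not combine, because the decorations have fluctuations of
their own. Our construction balances the tiles together with the
mechanism that enforces them.

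Section~\ref{sec2} contains two elementary lemmas, one on cosets and
one on wiring. In Section~\ref{sec3}, we fix the terminology for
tilings and define the tile set. Section~\ref{sec4} states the problems
and the theorems, and Section~\ref{sec5} contains the proofs, which do
not depend on any of the results cited above.

\section{Combinatorial Background and Notation}\label{sec2}

We write $\Z_g=\Z/g\Z$ and identify this group with $\{0,\dots,g-1\}$
when convenient. The symbol $[E]$ is $1$ if the statement $E$ is true,
and $0$ otherwise. The standard basis of $\Z^2$ is $e_1,e_2$.

Let $G$ be an Abelian group of order $g$, and let
$\iota\colon\Z_g\to G$ be a bijection with $\iota(0)=0$. Each $x\in G$
defines a colouring of the grid $\Z_g^2$ by
\begin{equation}\label{colour}
X=X(a,b):=x+\iota(a)+\iota(b)\,.
\end{equation}
If the grid is identified with $G\times G$ through $\iota$, the colour
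classes are the $g$ cosets of the subgroup $\{(u,-u)\,|\,u\in G\}$, and
$x$ determines which coset receives which colour. Every coset meets
every row and every column exactly once. In other words, all cosets
have the same $X$-rays in the two coordinate directions.

\begin{lemma}\label{cosets}
For the colourings~\eqref{colour}, one has:
\begin{itemize}
\item[{\rm (a)}] Let $f$ be a fixed function of at most two of the
  three quantities $a,b,X$. The number of grid points at which $f$
  takes a given value is the same for all $x\in G$.
\item[{\rm (b)}] Let $R\subset G$, and let $f$ be a fixed function of
  the triple $([a=0],[b=0],[X\in R])$. The number of grid points at
  which $f$ takes a given value is the same for all $x\in R$.
\end{itemize}
\end{lemma}

\begin{proof}
  As $(a,b)$ runs through the grid, each of the pairs $(a,b)$, $(a,X)$
  and $(b,X)$ takes each of its $g^2$ possible values once. This gives
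  (a).

  For (b), put $\rho=\card(R)$. The set of grid points with $X\in R$ is
  a union of $\rho$ cosets, so it has $\rho$ points in each row and in
  each column. It contains $(0,0)$, since $X(0,0)=x\in R$. Hence it has
  $1$, $\rho-1$, $\rho-1$ and $g\rho-2\rho+1$ points at which
  $([a=0],[b=0])$ equals $(1,1)$, $(1,0)$, $(0,1)$ and $(0,0)$,
  respectively. These numbers also determine those for its complement.
\end{proof}

We think of $(i,j)\in\Z^2$ as a unit square, the \emph{cell} in column
$i$ and row $j$. Its west, east, south and north sides are its
\emph{edges}, and data attached to them are written as
$x=(x_\we,x_\ea,x_\so,x_\no)$. Adjacent cells share an edge.

\begin{definition}
  A \emph{network} over a finite set $D$ assigns a relation
  $R_p\subset D^4$ to each cell $p$ of a rectangle. A \emph{solution}
  assigns an element of $D$ to each edge, including the outer ones,
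  such that the quadruple around $p$ lies in $R_p$ for all $p$.
\end{definition}

The next lemma is the familiar fact that any finite relation can be
wired on a grid. We include a proof because we need uniqueness of the
solutions and control of the border.

\begin{lemma}\label{wiring}
  Let $l\geq1$, $m\geq 2^{4l}+4l+3$ and $R\subset(\{0,1\}^l)^4$. There
  is a network over $\{0,1\}$ on the square $\{0,\dots,m-1\}^2$ whose
  solutions correspond bijectively to the elements of $R$. The solution
  that belongs to $(u_\we,u_\ea,u_\so,u_\no)$ has the following
  properties.
\begin{itemize}
\item[{\rm (a)}] Each side of the square shows its word in the rows
  $($resp., columns$)$ $1,\dots,l$, and zeros elsewhere.
\item[{\rm (b)}] The four corner cells carry only zeros. The bits of
  any other cell along a side are determined by the word on that side.
\end{itemize}
\end{lemma}

\begin{proof}
  A \emph{wire} is a path through the cells along which the bits on the
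  traversed edges are required to be equal. Two wires may pass through
  the same cell if they use different edges. For $1\leq i\leq l$, lay
  four wires. The first enters from the south and runs up column $i$.
  The second enters from the west along row $i$ and turns up column
  $l+i$. The third enters from the east along row $i$ and turns up
  column $2l+i$. These three end in row $m-l-2$. The fourth enters from
  the north along column $i$, follows row $m-1-i$ to column $3l+i$, and
  runs down to row $l$. No edge is used twice.

  The wires cross each of the rows $l+1,\dots,m-l-3$ in the columns
  $1,\dots,4l$. There are at least $2^{4l}$ such rows, and we reserve
  one for each quadruple $u\notin R$. In this row, for
  $1\leq i\leq4l$, the east edge of column $i$ records whether one of
  the first $i$ wires differs from the corresponding bit of $u$. Each
  cell computes this from its west edge and its wire, and the cell in
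  column $4l$ requires the result to be $1$. All remaining edges are
  required to carry $0$. The four words now determine all bits, and the
  requirements hold precisely when the words form an element of $R$.
  Cells along the sides are only used by wires that pass straight
  through them, which gives (a) and (b).
\end{proof}

\section{Tilings and Lattice Gases}\label{sec3}

\subsection{General Setting}

A \emph{tile set} $T$ is a finite set of unit squares with coloured
edges (Wang tiles). A \emph{configuration} is a map
$\omega\colon\Z^2\to T$, and a \emph{pattern} is such a map on a finite
subset of $\Z^2$. A \emph{defect} is a pair of adjacent cells whose
tiles have different colours on the common edge. A pattern without
defects is \emph{valid}, and a configuration without defects is a
\emph{tiling}. The set $T$ is \emph{aperiodic} if it admits a tiling,
but no tiling with a non-zero period.

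For finite $V\subset\Z^2$, let $d(\omega,V)$ be the number of defects
with both cells in $V$, and let $\partial V$ be the set of pairs of
adjacent cells of which exactly one lies in $V$. Thus
$\card(\partial V)$ is the perimeter of $V$.

\begin{definition}
\begin{itemize}
\item[{\rm (a)}] An \emph{observable of radius} $r\in\{1,2,\dots\}$ is
  a real function $\varphi$ on $T^{\Z^2}$ that only depends on the tiles
  in $[-r,r]^2$. For any function $\varphi$ on $T^{\Z^2}$, we write
  $\varphi_z(\omega)=\varphi(\omega(z+\cdot))$, and $\|\varphi\|$
  denotes the supremum norm.
\item[{\rm (b)}] A \emph{ground state} of a continuous function $h$ on
  $T^{\Z^2}$ is a measure that minimizes $\int h\,{\rm d}\nu$ among all
  translation invariant probability measures $\nu$.
\item[{\rm (c)}] The \emph{matching energy} $h^{\circ}(\omega)$ is the
  number of defects among the two pairs $\{0,e_1\}$ and $\{0,e_2\}$.
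\end{itemize}
\end{definition}

We shall also meet model sets with a non-Euclidean internal space; see
Baake {\it et al.} (1998). For $M\geq2$, let $H$ be the compact group
$\varprojlim\Z^2/M^k\Z^2$. It contains $\Z^2$ as a dense subgroup, and
$\{(z,z)\,|\,z\in\Z^2\}$ is a lattice in $\R^2\times H$. A non-empty
set $W\subset H$ that lies in the closure of its interior is a
\emph{window}, and $\varLambda(W)=W\cap\Z^2$ is its \emph{model set}.
The latter is \emph{regular} if the boundary of $W$ has Haar measure
$0$.

\subsection{A Tile Set that Simulates Itself}\label{constr}

The construction has four steps. Each step uses only the preceding
ones, so the definition is not circular.

\subsubsection{Letters and Labels}

Put $\kappa=2^{25}$ and $A=\{0,1\}^6\times\{0,1\}^\kappa$. A letter of
$A$ consists of a \emph{circuit bit}, two \emph{pointer bits}, three
\emph{auxiliary bits} and a \emph{broadcast word} of length $\kappa$.
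Let $G=A^4$, with bitwise addition modulo $2$, and let $g=\card(G)$.

A \emph{label} is a quadruple $\lambda=(R,O,j,\varepsilon)$ with
$$
R\subset(\{0,1\}^6)^4,\quad O\subset\{\we,\ea,\so,\no\},\quad
j\in\{0,\dots,\kappa\},\quad \varepsilon\in\Z_2^2\,.
$$
There are $2^{2^{24}+6}(\kappa+1)\leq2^\kappa$ labels, so we can fix an
injective code $\lambda\mapsto\langle\lambda\rangle\in\{0,1\}^\kappa$.
Let $G_\lambda$ be the set of all $x\in G$ for which there is a word
$v\in\{0,1\}^\kappa$ such that the following conditions hold.
\begin{itemize}
\item[(L1)] The six-bit parts of the four letters of $x$ form an
  element of $R$.
\item[(L2)] The broadcast word is $0$ on the edges in $O$, and it is
  $v$ on the other edges.
\item[(L3)] If the first pointer bit of $x_\so$ and the second pointer
  bit of $x_\we$ are both $1$, then $v=\langle\lambda\rangle$.
\item[(L4)] If $j\geq1$, the circuit bit of $x_\so$ is the $j$th bit of
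  $v$.
\end{itemize}
Thus a cell that is pointed at announces its own label, and (L4) feeds
the announcement into the circuit.

\subsubsection{The Circuit}

Fix a bijection $\iota\colon\Z_g\to G$ with $\iota(0)=0$. For
$\varepsilon\in\Z_2^2$, let $\iota_\varepsilon$ arise from $\iota$ by
exchanging the west and east components if $\varepsilon_1=1$, and the
south and north components if $\varepsilon_2=1$. Each
$\iota_\varepsilon$ is a bijection with $\iota_\varepsilon(0)=0$, and
\begin{equation}\label{parity}
\iota_\varepsilon(c)_\ea=\iota_{\varepsilon+e_1}(c)_\we\,,\qquad
\iota_\varepsilon(c)_\no=\iota_{\varepsilon+e_2}(c)_\so
\qquad(c\in\Z_g)\,.
\end{equation}

A \emph{state} is a quadruple $(\lambda,a,b,X)$, where $\lambda$ is a
label, $a,b\in\Z_g$ and $X\in G$. It is \emph{admissible} unless
$a=b=0$ and $X\notin G_\lambda$. With $\varepsilon$ the last entry of
$\lambda$, put
\begin{align*}
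Y_\we&=\begin{cases}X-\iota_\varepsilon(a),&a\neq0,\\
 (X-\iota_\varepsilon(a))_\we,&a=0,\end{cases}&
Y_\ea&=\begin{cases}X-\iota_\varepsilon(a),&a\neq-1,\\
 (X-\iota_\varepsilon(a))_\ea,&a=-1,\end{cases}\\
Y_\so&=\begin{cases}X-\iota_\varepsilon(b),&b\neq0,\\
 (X-\iota_\varepsilon(b))_\so,&b=0,\end{cases}&
Y_\no&=\begin{cases}X-\iota_\varepsilon(b),&b\neq-1,\\
 (X-\iota_\varepsilon(b))_\no,&b=-1.\end{cases}
\end{align*}

Consider a $5\times5$ array of squares, called \emph{units}, where unit
$(i,j)$ lies in column $i$ and row $j$, for $1\leq i,j\leq5$. A row of
the array has six vertical sides, and a column has six horizontal
sides. A state puts \emph{signals} on these sides as follows. They are
listed from west to east and from south to north, and $*$ is a blank.
\begin{equation}\label{table}
\begin{array}{l|cccccc}
\text{row }1&b&b&b&b&b&b\\
\text{row }2&a&a&a&a&a&a+1\\
\text{row }3&Y_\we&X&X&X&X&Y_\ea\\
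\text{row }4&*&*&*&[X\in G_\lambda]&[a=0]&*\\
\text{row }5&b&b&b&b&b&b\\ \hline
\text{column }1&a&a&a&a&a&a\\
\text{column }2&b&b&b&b&b&b+1\\
\text{column }3&Y_\so&X&X&X&X&Y_\no\\
\text{column }4&*&*&*&*&[b=0]&*\\
\text{column }5&a&a&a&a&a&a
\end{array}
\end{equation}

The signals lie in the disjoint union of $\Z_g$, $G$, $A$, $\{0,1\}$
and $\{*\}$. Encode them injectively by binary words of a common
length, such that the first bit is $1$ precisely for the signal
$0\in\Z_g$. The \emph{word} on a side of a unit is the code of its
signal, followed by $\langle\lambda\rangle$ if the side lies between
two units, and by $\kappa$ zeros if it lies on the border of the array.
Let $l$ be the length of these words.

To each unit, assign the relation that consists of the quadruples of
words it shows in admissible states. Fix an even $m\geq2^{4l}+4l+3$,
and replace each unit by the network of Lemma~\ref{wiring} for its
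relation. This gives a network for the circuit bits on the square
$$
S=\{0,\dots,n-1\}^2,\qquad n:=5m\,.
$$
Let $\alpha$ be the first bit of the word at the east end of row $2$ of
the array, and let $\beta$ be the first bit of the word at the north
end of column $2$. In a state, $\alpha=[a=-1]$ and $\beta=[b=-1]$.

\subsubsection{The Pointers}

We next impose conditions on the pointer bits and the auxiliary bits in
$S$. Rows and columns now consist of cells again.
\begin{itemize}
\item[(P1)] For each pointer bit, the west and east edges of a cell
  agree, and so do its south and north edges. In the diagonal cells
  $(i,i)$, the west and south edges agree as well. As exceptions, the
  west--east condition is dropped for the first pointer in the last
  column, and the south--north condition is dropped for the second
  pointer in the top row.
\item[(P2)] For $i=1,2$, the $i$th auxiliary bit on an edge between two
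  cells of the bottom row is the sum, in $\Z$, of the $i$th pointer
  bits on the south edges to its left. Each cell adds its own bit to
  this running sum, and the last cell requires the total to be $1$.
\item[(P3)] For a cell of the last column, call the first pointer bit
  on its west edge its \emph{input}. On an edge between two cells of
  this column, the three auxiliary bits are $\alpha$, the input of the
  cell below, and the input of the top cell. (The first and third are
  copied along the column and compared with their source in one cell.)
  The first pointer bit on the east edge of a cell is its own input if
  $\alpha=0$. If $\alpha=1$, it is the input of the cell below, where
  the bottom cell uses the top cell instead.
\item[(P4)] The mirror image of (P3) in the diagonal holds in the top
  row, for the second pointer and with $\beta$ in place of $\alpha$.
\end{itemize}
The edges used for auxiliary bits in (P2), (P3) and (P4) are distinct,
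and all other auxiliary bits are required to be $0$. Each requirement
involves the edges of a single cell. Together with the circuit, they
therefore define a network $(R_p)_{p\in S}$ over $\{0,1\}^6$.

\subsubsection{The Tiles}

Identify $S$ with $\Z_n^2$, and give $p\in S$ the label
$$
\lambda_p=(R_p,\,O_p,\,j_p,\,p\bmod2)\,.
$$
Here, $O_p$ is the set of edges of $p$ on the border of $S$. Further,
$j_p=j$ if the south edge of $p$ carries the $j$th of the last $\kappa$
bits of the word on the south side of unit $(3,3)$, and $j_p=0$ for all
other cells.

\begin{definition}\label{tiles}
  Let
  $$
  \cT:=\{(p,x)\,|\,p\in\Z_n^2,\ x\in G_{\lambda_p}\}\,,
  $$
  where the west, east, south and north colours of $(p,x)$ are
  $(p,x_\we)$, $(p+e_1,x_\ea)$, $(p,x_\so)$ and $(p+e_2,x_\no)$. We
  call $p$ the \emph{position} of the tile, and we set $M:=gn$.
\end{definition}

\section{Stability of Matching Rules: Problems and Main Results}\label{sec4}

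\subsection{The Boundary Problem and the Stability Problem}

For patterns $P$ and $Q$, let $N_P(Q)$ be the number of translates of
$P$ that are contained in $Q$.

\begin{definition}[Boundary and Stability Problem]\hfill
\begin{quote}
  {\sc Strict Boundary}.\\
  Find an aperiodic tile set such that, for each non-empty pattern $P$,
  there are numbers $f_P$ and $C_P$ with
  $$|N_P(Q)-f_P\card(V)|\leq C_P\card(\partial V)$$
  for all finite $V\subset\Z^2$ and all valid patterns $Q$ on $V$.
\end{quote}
\begin{quote}
  {\sc Stability}.\\
  Find an aperiodic tile set and a measure $\mu$ such that, for each
  $r$, the only ground state of $h^{\circ}+\varphi$ is $\mu$ whenever
  $\varphi$ is an observable of radius $r$ of sufficiently small norm.
\end{quote}
\end{definition}

\begin{remark}
  Condition (A) in Adiceam {\it et al.} (2016) is the case of {\sc
  Strict Boundary} in which $P$ is a single tile and $Q$ is part of a
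  tiling. Their condition (B) extends it to patterns and patches that
  satisfy the matching rules. Since both $P$ and $Q$ are arbitrary
  above, a solution of {\sc Strict Boundary} meets both conditions.
\end{remark}

\subsection{Main Results}

From now on, $C:=162M^8$. The first theorem controls all
configurations, with or without defects.

\begin{theorem}\label{main}
  The tile set $\cT$ is aperiodic, and its tilings carry a unique
  translation invariant probability measure $\mu$. For every
  configuration $\omega$, every finite $V\subset\Z^2$ and every
  observable $\varphi$ of radius $r$, one has
  \begin{equation}\label{estimate}
  \Big|\sum_{z\in V}\varphi_z(\omega)-\card(V)\int\varphi\,{\rm d}\mu\Big|
  \leq Cr^2\|\varphi\|\,\big(\card(\partial V)+d(\omega,V)\big)\,.
  \end{equation}
  In particular, $\cT$ solves {\sc Strict Boundary}.
\end{theorem}

As the constant grows only quadratically in $r$, all ranges can be
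perturbed at the same time.

\begin{theorem}\label{stable}
  For $r\geq1$, let $\varphi^{(r)}$ be an observable of radius $r$ on
  $\cT^{\Z^2}$, and assume that
  $$
  \delta:=\sum_{r\geq1}r^2\|\varphi^{(r)}\|<1/C\,.
  $$
  For $h=h^{\circ}+\sum_r\varphi^{(r)}$, one has:
  \begin{itemize}
  \item[{\rm (a)}] The only ground state of $h$ is $\mu$. In
    particular, $\cT$ solves {\sc Stability}.
  \item[{\rm (b)}] If $\omega'$ differs from a tiling $\omega$ in
    finitely many cells and has $d$ defects, then
    $$\sum_{z\in\Z^2}\big(h_z(\omega')-h_z(\omega)\big)\geq(1-C\delta)\,d\,.$$
  \end{itemize}
\end{theorem}

This covers, for instance, all weak pair potentials that decay like
$|z|^{-\gamma}$ with $\gamma>4$. It also has a consequence in ergodic
optimization. For expanding maps, such as the one-sided full shift, a
generic Lipschitz function is optimized by a periodic orbit (Contreras,
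2016). The analogous statement for two-dimensional full shifts is
false. Here, the distance of two configurations is $2^{-j}$, where $j$
is the least maximum norm of a cell at which they differ.

\begin{corollary}\label{lip}
  The Banach space of Lipschitz functions on $\cT^{\Z^2}$ contains a
  non-empty open set of functions whose only ground state is the
  non-periodic measure $\mu$.
\end{corollary}

No other choice of tiles can improve the weight $r^2$.

\begin{theorem}\label{sharp}
  Let $T$ be any aperiodic tile set, and let $r\geq3$. There is an
  observable $\varphi$ of radius $r$ with $\|\varphi\|\leq9/r^2$ such
  that no ground state of $h^{\circ}+\varphi$ is carried by the tilings.
\end{theorem}

Finally, the stable structures are quasicrystals in the sense of the
cut and project method.

\begin{theorem}\label{model}
  In every tiling by $\cT$, the cells occupied by a given tile form
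  either the empty set or a regular model set with internal space
  $H=\varprojlim\Z^2/M^k\Z^2$.
\end{theorem}

\section{Analysis of the Tile Set and Proofs}\label{sec5}

\subsection{Frames and Supertiles}

A \emph{frame} is a valid pattern on $S$, or a translate of one, in
which the tile at $p$ has position $p$ for all $p\in S$. We begin by
listing the frames.

\begin{proposition}\label{frames}
  Up to translation, the frames correspond bijectively to the
  quadruples $(q,a,b,x)\in\Z_n^2\times\Z_g\times\Z_g\times G$ such that
  $(q,x)\in\cT$ if $a=b=0$. The circuit of the frame $F(q,a,b,x)$ is in
  the state $(\lambda_q,a,b,X)$, where
  \begin{equation}\label{mask}
  X=x+\iota_\varepsilon(a)+\iota_\varepsilon(b)\,,\qquad
  \varepsilon=q\bmod2\,.
  \end{equation}
  The frame $F(q',a',b',x')$ fits to the east of $F(q,a,b,x)$ if and
  only if $(a',b')=(a+1,b)$ and
  $$
  \begin{cases}
  q'=q\ \text{ and }\ x'=x,&\text{if }a\neq-1,\\
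  q'=q+e_1\ \text{ and }\ x'_\we=x_\ea,&\text{if }a=-1.
  \end{cases}
  $$
  The analogous statement holds to the north, with the roles of $a$ and
  $b$ exchanged.
\end{proposition}

\begin{proof}
  \textit{Step 1: The circuit bits.} Consider words on the sides of the
  units that satisfy all $25$ relations. Each relation forces the inner
  sides of its unit to show the same label, so there is one label
  $\lambda$ throughout. Along each row or column of~\eqref{table} that
  carries one of the variables $a,b,X$, the value of this variable is
  copied from side to side. The units $(1,2)$ and $(5,2)$ identify the
  three copies of $a$, the units $(2,1)$ and $(2,5)$ those of $b$, and
  the unit $(3,3)$ the two copies of $X$. Every other signal lies on a
  unit that also shows the variables on which it depends, so it has the
  value given in~\eqref{table}. Finally, the unit $(4,4)$ excludes the
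  case that $a=b=0$ and $X\notin G_\lambda$. Hence the words come from
  a unique admissible state. Conversely, every admissible state
  satisfies the relations. By Lemma~\ref{wiring}, the solutions of the
  circuit correspond bijectively to the admissible states.
  \medskip

  \textit{Step 2: The pointer and auxiliary bits.} By (P1), there are
  sets $Q_1,Q_2\subset\Z_n$ such that the $i$th pointer bit of the cell
  $p$ is $[p_2\in Q_i]$ on its west edge and $[p_1\in Q_i]$ on its
  south edge. Condition (P2) says that $Q_i=\{q_i\}$ for some
  $q=(q_1,q_2)$. Given $\alpha$ and $\beta$, each $q$ yields exactly
  one solution of (P1)--(P4). On the west and south sides of $S$, the
  two pointers mark the places $(q_1,q_2)$. On the east side, they mark
  $(q_1+\alpha,q_2)$, and on the north side $(q_1,q_2+\beta)$.
  \medskip

  \textit{Step 3: The broadcast.} By (L2), all inner edges of $S$ carry
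  the same word $v$. The hypothesis of (L3) holds in the cell $q$ and
  in no other, so (L3) says that $v=\langle\lambda_q\rangle$. Condition
  (L4) says that $v=\langle\lambda\rangle$. Thus a frame is the same as
  a point $q$ together with an admissible state of the form
  $(\lambda_q,a,b,X)$. Define $x$ by~\eqref{mask}. Since $X=x$ for
  $a=b=0$, the first assertion follows.
  \medskip

  \textit{Step 4: Neighbours.} Auxiliary bits and broadcast words
  vanish on the border of a frame. Hence the second frame fits to the
  east of the first precisely when $b'=b$, $a'=a+1$,
  $q'=q+[a=-1]\,e_1$ and $Y'_\we=Y_\ea$. Assume the first three
  conditions. For $a\neq-1$, the fourth reads
  $x'+\iota_\varepsilon(b)=x+\iota_\varepsilon(b)$. For $a=-1$, as $n$
  is even, it reads
  $$
  x'_\we+\iota_{\varepsilon+e_1}(b)_\we=x_\ea+\iota_\varepsilon(b)_\ea\,,
  $$
  which means $x'_\we=x_\ea$ by~\eqref{parity}. The vertical case is
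  the same.
\end{proof}

Since the frames $F(q,1,1,x)$ exist for all $q$ and $x$, the set $\cT$
is not empty.

\begin{definition}
  For $t=(q,x)\in\cT$, the \emph{supertile} $\sigma(t)$ is the
  $M\times M$ pattern that has the frame $F(q,a,b,x)$ on the square
  $(an,bn)+S$, for $0\leq a,b<g$. We apply $\sigma$ to patterns tile by
  tile. A \emph{$k$-block} of a configuration is a square of side $M^k$
  on which it agrees with a translate of $\sigma^k(t)$ for some $t$.
\end{definition}

By Proposition~\ref{frames}, the map $\sigma$ is injective, supertiles
are valid, and two supertiles fit side by side if and only if the two
tiles do. Thus a pattern $P$ is valid if and only if $\sigma(P)$ is.

\begin{lemma}\label{blocks}
  For any configuration $\omega$ and any $k\geq1$, one has:
  \begin{itemize}
  \item[{\rm (a)}] Two $k$-blocks of $\omega$ are equal or disjoint.
  \item[{\rm (b)}] If $\omega$ has no defect in
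    $z+[-4M^k,4M^k]^2$, then $z$ lies in the central $k$-block of a
    copy of $\sigma^k(P)$ in $\omega$, where $P$ is a valid $3\times3$
    pattern.
  \end{itemize}
\end{lemma}

\begin{proof}
  Suppose that two $1$-blocks share a cell. The position of its tile
  locates a frame that belongs to both blocks, and the pair $(a,b)$ of
  this frame locates the blocks. So they are equal. If two $k$-blocks
  with $k>1$ share a cell, then, by induction, they share a
  $(k-1)$-block, so their subdivisions are aligned. As $\sigma^{k-1}$
  is injective, we obtain two supertiles that agree on a non-empty
  overlap, and the case $k=1$ applies. This proves (a).

  For (b), consider a valid pattern on a rectangle with sides at least
  $2M$. Positions increase by $e_1$ to the east and by $e_2$ to the
  north, so the complete frames form a rectangular array. By
  Proposition~\ref{frames}, the pairs $(a,b)$ increase in the same way.
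  The complete groups of $g\times g$ frames that start with
  $(a,b)=(0,0)$ therefore form a rectangular array, which omits fewer
  than $M$ rows or columns of cells on each side. Within a group,
  $(q,x)$ is constant, and it lies in $\cT$ because of the first frame.
  Hence the array is a translate of $\sigma(P')$ for a valid pattern
  $P'$. Apply this argument $k$ times to the given square. At most
  $M+\dots+M^k\leq2M^k$ rows or columns are lost on each side. The
  resulting array of $k$-blocks covers $z+[-2M^k,2M^k]^2$, so it
  includes the block of $z$ and its eight neighbours.
\end{proof}

\subsection{The Composition of Supertiles}

The \emph{composition} of a pattern is the list of the numbers of
copies of all tiles in it. The following result is the purpose of the
construction.

\begin{proposition}\label{composition}
  The composition of $\sigma(t)$ depends only on the position of $t$.
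  The composition of $\sigma^2(t)$ is the same for all $t\in\cT$.
\end{proposition}

\begin{proof}
  Fix $p,q\in\Z_n^2$, and let $t=(q,x)$ with $x\in G_{\lambda_q}$. Each
  of the $g^2$ frames of $\sigma(t)$ has one tile of position $p$, and
  we determine what this tile depends on. Its broadcast words are fixed
  by $q$. Its pointer and auxiliary bits are fixed by $q$ too, except
  that they may depend on $a$ if $p$ is in the last column of $S$, and
  on $b$ if $p$ is in the top row. By Lemma~\ref{wiring}, its circuit
  bits are a function of the four words of the unit $(i,j)$ that
  contains $p$.

  Associate the variables $a,b,X,a$ with the columns $1,2,3,5$ of the
  array of units, and the variables $b,a,X,b$ with its rows $1,2,3,5$.
  Column $4$ and row $4$ receive no variable. Inspection
  of~\eqref{table} shows that, for $(i,j)\neq(4,4)$ and fixed
  $\lambda=\lambda_q$, the words of the unit $(i,j)$ are functions of
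  the variables of column $i$ and row $j$. In particular, $Y_\we$ and
  $Y_\ea$ occur only on the units $(1,3)$ and $(5,3)$, while $Y_\so$
  and $Y_\no$ occur only on $(3,1)$ and $(3,5)$. The last column of $S$
  lies in column $5$ of the array, and the top row in row $5$.
  Consequently, the entire tile at $p$ is a fixed function of at most
  two of $a,b,X$. For $(i,j)=(4,4)$, it is a fixed function of
  $([a=0],[b=0],[X\in G_{\lambda_q}])$.

  By~\eqref{mask} and Lemma~\ref{cosets}, the number of frames of
  $\sigma(t)$ with a given tile at $p$ does not depend on $x$. This is
  the first assertion. The second follows because every supertile has
  exactly $g^2$ tiles of each position.
\end{proof}

To count patterns that straddle several supertiles, we need that
$\sigma$ \emph{forces the border} in the sense of Kellendonk (1995).

\begin{lemma}\label{border}
  Let $P$ be a valid $3\times3$ pattern with central tile $t$. Then $t$
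  determines the tiles of $\sigma^k(P)$ up to distance $M^{k-1}$, in
  the maximum norm, from the central $k$-block.
\end{lemma}

\begin{proof}
  It suffices to treat $k=1$ and then to apply $\sigma^{k-1}$. The tile
  $t$ determines the positions of its eight neighbours. Hence it
  determines $(q,a,b)$ for every frame of $\sigma(P)$, and with it
  everything except the circuit bits. Consider a cell outside
  $\sigma(t)$ that touches $\sigma(t)$. Either it is a corner cell of
  its unit, or it lies along a side of its unit that is shared with
  $\sigma(t)$. By Lemma~\ref{wiring}(b), its circuit bits are zero in
  the first case, and they are determined by a word of $\sigma(t)$ in
  the second.
\end{proof}

\subsection{The Strict Boundary Condition}

\begin{proof}[Proof of Theorem~\ref{main}]
  \textit{Step 1: Aperiodicity.} The patterns $\sigma^k(t)$ are valid,
  so tilings exist by compactness. By Lemma~\ref{blocks}, the
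  $k$-blocks of a tiling form a single square grid of mesh $M^k$. A
  period of the tiling preserves this grid. Hence it lies in $M^k\Z^2$
  for all $k$, and so it is zero.
  \medskip

  \textit{Step 2: Exact sums.} Let $\varphi$ have radius $r$. Choose
  the least $k\geq1$ with $M^{k-1}\geq r$, and put $L=M^{k+2}$, so that
  $L\leq M^4r$. Call a $(k+2)$-block of $\omega$ \emph{good} if it is
  the central block of a copy of $\sigma^{k+2}(P)$ for some valid
  $3\times3$ pattern $P$.

  Let $B$ be a good block, and let $t$ be the central tile of $P$. Then
  $B$ is the union of the $k$-blocks $\sigma^k(s)$, where $s$ runs
  through the tiles of $\sigma^2(t)$. Each such $s$ is the centre of a
  valid $3\times3$ pattern in $\sigma^2(P)$. By Lemma~\ref{border}, the
  sum of $\varphi_z(\omega)$ over the $k$-block of $s$ depends on $s$
  alone. Proposition~\ref{composition} now gives
  \begin{equation}\label{exact}
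  \sum_{z\in B}\varphi_z(\omega)=c(\varphi)\card(B)\,,
  \end{equation}
  with a number $c(\varphi)$ that depends neither on $B$ nor on
  $\omega$. Clearly, $|c(\varphi)|\leq\|\varphi\|$.
  \medskip

  \textit{Step 3: The remaining cells.} The good blocks contained in
  $V$ are disjoint by Lemma~\ref{blocks}(a). Let $z\in V$ lie in none
  of them. By Lemma~\ref{blocks}(b), the square $z+[-4L,4L]^2$ either
  is not contained in $V$, in which case it contains a pair from
  $\partial V$, or it contains a defect with both cells in $V$. A given
  pair lies in at most $(8L+1)^2\leq81M^8r^2$ such squares. Since
  $|\varphi_z(\omega)-c(\varphi)|\leq2\|\varphi\|$, we
  obtain~\eqref{estimate} with $c(\varphi)$ in place of
  $\int\varphi\,{\rm d}\mu$.
  \medskip

  \textit{Step 4: Invariant measures.} Integrate this inequality
  against a translation invariant probability measure $\nu$, divide by
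  $\card(V)$, and let $V$ run through large squares. The result is
  \begin{equation}\label{measures}
  \Big|\int\varphi\,{\rm d}\nu-c(\varphi)\Big|
  \leq Cr^2\|\varphi\|\int h^{\circ}\,{\rm d}\nu\,.
  \end{equation}
  The tilings form a non-empty compact invariant set, so they carry an
  invariant probability measure $\mu$. By~\eqref{measures}, one has
  $\int\varphi\,{\rm d}\mu=c(\varphi)$ for all observables. This
  determines $\mu$ and proves~\eqref{estimate}.
  \medskip

  \textit{Step 5: Patterns.} Translate a given pattern $P$ so that its
  domain contains $0$, and choose $r$ such that the domain lies in
  $[-r,r]^2$. Let $\varphi$ be the indicator function of $P$. Extend a
  valid pattern $Q$ on $V$ in any way to a configuration $\omega$. Then
  $d(\omega,V)=0$, and $\sum_{z\in V}\varphi_z(\omega)$ differs from
  $N_P(Q)$ by at most $(2r+1)^2\card(\partial V)$. Hence {\sc Strict
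  Boundary} holds with $f_P=c(\varphi)$ and $C_P=(C+9)r^2$.
\end{proof}

\subsection{Stability and its Limits}

\begin{proof}[Proof of Theorem~\ref{stable}]
  Summing~\eqref{measures} over the observables $\varphi^{(r)}$ gives
  $$
  \int h\,{\rm d}\nu-\int h\,{\rm d}\mu
  \geq(1-C\delta)\int h^{\circ}\,{\rm d}\nu\,.
  $$
  The right-hand side is positive unless $\nu$ is carried by the
  tilings, in which case $\nu=\mu$. This proves (a).

  The sum in (b) converges absolutely, since one cell affects at most
  $(2r+1)^2$ translates of $\varphi^{(r)}$. Fix $r$, write
  $\varphi=\varphi^{(r)}$, and choose $k$ and $L$ as above. Let $V$ be
  a square made of $(k+2)$-blocks of $\omega$ that contains all cells
  within distance $r$ of a modified cell. Then
  $\varphi_z(\omega')=\varphi_z(\omega)$ for $z\notin V$, and
  $\sum_{z\in V}\varphi_z(\omega)=c(\varphi)\card(V)$
  by~\eqref{exact}. The complement of $V$ is a union of blocks of
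  $\omega'$. By Lemma~\ref{blocks}(a), every good block of $\omega'$
  that meets $V$ therefore lies in $V$. By Lemma~\ref{blocks}(b), these
  blocks cover all but at most $(8L+1)^2d$ cells of $V$. Thus
  $$
  \Big|\sum_{z\in\Z^2}\big(\varphi_z(\omega')-\varphi_z(\omega)\big)\Big|
  \leq Cr^2\|\varphi\|\,d\,.
  $$
  Now sum over $r$, and note that $h^{\circ}$ contributes exactly $d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lip}]
  Let $f$ have Lipschitz constant $K$. Define $f^{(r)}(\omega)$ by
  evaluating $f$ after all tiles outside $[-r,r]^2$ have been replaced
  by a fixed tile. Then $f$ is the sum of the observables
  $\varphi^{(1)}=f^{(1)}$ and $\varphi^{(r)}=f^{(r)}-f^{(r-1)}$,
  $r\geq2$, and the latter have norm at most $2^{-r}K$. Hence
  $\delta\leq\|f\|+6K$, and Theorem~\ref{stable} applies to
  $h^{\circ}+f$ whenever $\|f\|+6K<1/C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
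  Take a tiling and, for each $z\in r\Z^2$, copy the tile at $z$ to the
  cells $z+e_1$ and $z+e_2$. This creates a defect at each such $z$,
  since otherwise one tile would tile the plane periodically. On the
  other hand, there are at most eight defects per point of $r\Z^2$. Let
  $\nu$ be a weak limit point of the averages of the translates of this
  configuration over large squares. Put $\varphi=-9/r^2$ if there is a
  defect in $[-r,r]^2$, and $\varphi=0$ otherwise. Every translate of
  our configuration has a defect in this square, so
  $$
  \int(h^{\circ}+\varphi)\,{\rm d}\nu\leq\frac{8}{r^2}-\frac{9}{r^2}<0\,.
  $$
  For a measure carried by the tilings, the integral is $0$.
\end{proof}

\subsection{The Windows}

The last proof is the usual coincidence argument for substitutions of
constant length; compare Dekking (1978) and Lee \& Moody (2001).

\begin{proof}[Proof of Theorem~\ref{model}]
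  The south-west tile of $\sigma(t)$ has position $0$. Its circuit bits
  vanish, so it depends only on the position of $t$. Consequently, the
  south-west tile $s_0$ of $\sigma^2(t)$ does not depend on $t$ at all.
  By induction, the proportion of cells of $\sigma^{2j}(t)$ whose tile
  depends on $t$ is at most $(1-M^{-4})^j$.

  Let $\omega$ be a tiling. For $s\in\cT$, put
  $\varLambda_s=\{z\,|\,\omega(z)=s\}$, and let $U_s\subset H$ be the
  union of all cosets $z+M^jH$ with $z+M^j\Z^2\subset\varLambda_s$. The
  sets $U_s$ are open and pairwise disjoint. Since the $2j$-blocks of
  $\omega$ form a grid, the first paragraph shows that their union has
  full Haar measure. The set $W_s=U_s\cup\varLambda_s$ satisfies
  $\varLambda(W_s)=\varLambda_s$. It contains $U_s$ and is disjoint
  from $U_{s'}$ for $s'\neq s$, so its boundary has measure $0$.

  It remains to show that each $z\in\varLambda_s$ lies in the closure
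  of $U_s$. Let $\sigma^j(t)$ be the $j$-block that contains $z$. It
  lies in a $(j+2)$-block, so $t$ occurs in some $\sigma^2(t')$. By
  Proposition~\ref{composition}, $t$ also occurs in $\sigma^2(s_0)$.
  Every $(j+4)$-block has $\sigma^{j+2}(s_0)$ in its south-west corner,
  and hence it has a $j$-block $\sigma^j(t)$ at a fixed place. Thus
  $z'+M^{j+4}\Z^2\subset\varLambda_s$ for some $z'\in z+M^j\Z^2$. So
  $U_s$ meets $z+M^jH$ for every $j$, as required.
\end{proof}

\begin{remark}
  We have made no attempt to keep $\cT$ small, and the radius of
  stability $1/C$ is accordingly tiny. Our model sets are
  limit-periodic, and the results concern zero temperature. We do not
  know whether {\sc Strict Boundary} has a solution with a Euclidean
  internal space, or whether a tile set of the present kind has
  non-periodic Gibbs states at positive temperature.
\end{remark}

\section*{References}

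\begingroup\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}

\item Adiceam, F., Damanik, D., G\"ahler, F., Grimm, U., Haynes, A.,
  Julien, A., Navas, A., Sadun, L. \& Weiss, B. (2016). Open problems
  and conjectures related to the theory of mathematical quasicrystals.
  {\it Arnold Math. J.} {\bf 2}, 579--592; arXiv:1604.06280.

\item Baake, M., Gritzmann, P., Huck, C., Langfeld, B. \& Lord, K.
  (2006). Discrete tomography of planar model sets. {\it Acta Cryst.}
  A{\bf 62}, 419--433; arXiv:math/0609393.

\item Baake, M., Moody, R. V. \& Schlottmann, M. (1998).
  Limit-(quasi)periodic point sets as quasicrystals with $p$-adic
  internal spaces. {\it J. Phys. A} {\bf 31}, 5755--5765.

\item Berger, R. (1966). The undecidability of the domino problem.
  {\it Mem. Amer. Math. Soc.} {\bf 66}.

\item Contreras, G. (2016). Ground states are generically a periodic
  orbit. {\it Invent. Math.} {\bf 205}, 383--412.

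\item Dekking, F. M. (1978). The spectrum of dynamical systems arising
  from substitutions of constant length. {\it Z. Wahrsch. Verw.
  Gebiete} {\bf 41}, 221--239.

\item Durand, B., Romashchenko, A. \& Shen, A. (2012). Fixed-point tile
  sets and their applications. {\it J. Comput. System Sci.} {\bf 78},
  731--764.

\item van Enter, A., Koivusalo, H. \& Mi\k{e}kisz, J. (2020). Sturmian
  ground states in classical lattice-gas models. {\it J. Stat. Phys.}
  {\bf 178}, 832--844.

\item G\'acs, P. (2001). Reliable cellular automata with
  self-organization. {\it J. Stat. Phys.} {\bf 103}, 45--267.

\item G{\l}odkowski, D. \& Mi\k{e}kisz, J. (2025). On non-stability of
  one-dimensional non-periodic ground states. {\it J. Stat. Phys.}
  {\bf 192}.

\item Gonschorowski, J. S., Quas, A. \& Siefken, J. (2021). Support
  stability of maximizing measures for shifts of finite type. {\it
  Ergodic Theory Dynam. Systems} {\bf 41}, 869--880.

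\item Ishai, Y., Sahai, A. \& Wagner, D. (2003). Private circuits:
  securing hardware against probing attacks. In {\it CRYPTO 2003},
  Lecture Notes in Comput. Sci. {\bf 2729}, 463--481.

\item Kellendonk, J. (1995). Noncommutative geometry of tilings and gap
  labelling. {\it Rev. Math. Phys.} {\bf 7}, 1133--1180.

\item Lee, J.-Y. \& Moody, R. V. (2001). Lattice substitution systems
  and model sets. {\it Discrete Comput. Geom.} {\bf 25}, 173--201.

\item Mi\k{e}kisz, J. (1997). Stable quasicrystalline ground states.
  {\it J. Stat. Phys.} {\bf 88}, 691--711.

\item Mi\k{e}kisz, J. \& Radin, C. (1986). The unstable chemical
  structure of quasicrystalline alloys. {\it Phys. Lett. A} {\bf 119},
  133--134.

\item Mozes, S. (1989). Tilings, substitution systems and dynamical
  systems generated by them. {\it J. Analyse Math.} {\bf 53}, 139--186.

\item Radin, C. (1985). Tiling, periodicity, and crystals. {\it J.
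  Math. Phys.} {\bf 26}, 1342--1344.

\item Robinson, R. M. (1971). Undecidability and nonperiodicity for
  tilings of the plane. {\it Invent. Math.} {\bf 12}, 177--209.

\item Solomon, Y. (2014). A simple condition for bounded displacement.
  {\it J. Math. Anal. Appl.} {\bf 414}, 134--148.

\end{list}
\endgroup

\end{document}
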